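\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bk}{\boldsymbol\kappa}
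\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Multiplicities of Zeros of Hecke Eigenforms on Shimura Curves and Modular Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:}
A modular form of weight $k$ can vanish to order proportional to $k$ at a single point. For Hecke eigenforms, mass equidistribution improves this to $o(k)$ wherever it is known. We prove that the order of vanishing of a cuspidal eigenform of even weight is bounded independently of the weight and of the point. This holds on the compact Shimura curves $X_1^D(N)$ and on the modular curves $X_1(N)$ of every level. It follows that an eigenform has $\gg k$ distinct zeros, and we obtain a non-vanishing theorem for central Rankin--Selberg values that is uniform in the weight and in the imaginary quadratic field. The proof turns the Hecke relations into $p$-adic differential equations of bounded order.

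\smallskip\noindent
\textsf{\textbf{Hecke eigenforms $\cdot$ order of vanishing $\cdot$ $p$-adic uniformization}}

\noindent
\textsf{\textbf{MSC Primary: 11F11 $\cdot$ MSC Secondary: 11F33, 11F85, 11G18}}
\end{abstract}

\noindent
Fix a product $D$ of an even number of distinct primes and an integer $N\ge1$ prime to $D$. In a maximal order of the rational quaternion algebra of discriminant $D$, let $\Gamma=\Gamma_1^D(N)$ be the group of elements of norm one that are upper triangular and unipotent modulo $N$. For $D=1$ this is $\Gamma_1(N)$, and for $D>1$ the quotient $\Gamma\backslash\HH$ is a compact Shimura curve. An \emph{eigenform} is a nonzero holomorphic cusp form of even weight $k$ on $\Gamma$ that is an eigenvector of $T_\ell$ and $\langle\ell\rangle$ for all primes $\ell\nmid DN$. The number of its zeros is proportional to $k$. We ask how many of them can coincide.

For arbitrary forms the valence bound $\ord_\tau f=O(k)$ is sharp, as the powers of a fixed form show. For eigenforms of level one, Rudnick~\cite{Rud} showed that equidistribution of mass forces equidistribution of zeros, and Holowinsky and Soundararajan~\cite{HS} proved the former (see~\cite{NPS} for newforms on $\Gamma_0(N)$). This gives $\ord_\tau f=o(k)$. The effective version of Lester, Matom\"aki and Radziwi\l\l~\cite{LMR} saves a small power of $\log k$, and finer information is available high in the cusp~\cite{GS,LMR}. For $D>1$, Nelson~\cite{Nel} has reduced mass equidistribution to a conjecture on sums of Hecke eigenvalues, and Creech~\cite{Cre} has proved it for almost all forms.

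Our main result removes the dependence on the weight.

\begin{maintheorem}\label{thm:main}
There is a constant $C=C(D,N)$ such that
\[
  \ord_\tau f\le C
\]
for every eigenform $f$ on $\Gamma_1^D(N)$, of any even weight, and every $\tau\in\HH$.
\end{maintheorem}

\begin{maincorollary}\label{cor:distinct}
There is a constant $c=c(D,N)>0$ such that every eigenform of sufficiently large weight $k$ has at least $ck$ distinct zeros in $\Gamma\backslash\HH$.
\end{maincorollary}

\begin{remark}
\begin{enumerate}
\item One cannot take $C=1$ in general: a form of level one and weight $k\equiv2\pmod 6$ has a multiple zero at $e^{2\pi i/3}$.
\item The constant comes from Noetherian arguments, and we obtain no numerical value for it.
\end{enumerate}
\end{remark}

At CM points, Theorem~\ref{thm:main} becomes a statement about $L$-functions. The constant below depends on neither $k$ nor $K$.

\begin{maincorollary}\label{cor:L}
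Let $f$ be a newform of even weight $k$ on $\Gamma_0(DN)$. Let $K$ be an imaginary quadratic field in which the primes dividing $D$ are inert and those dividing $N$ split. Then there are an integer $0\le n\le C(D,N)$ and an unramified anticyclotomic Hecke character $\xi$ of $K$, with archimedean component $z\mapsto(z/\bar z)^{k/2+n}$, such that $L(\frac12,f\times\xi)\ne0$.
\end{maincorollary}

The proof is $p$-adic. Part of the curve, and all of it when $D>1$, is uniformized by a space that is \'etale over $\PP^1$. There the Hecke relations are linear difference equations for a compact $p$-adic group $G$ of M\"obius transformations. We convert them into differential equations on discs of radius $1/Q$, where $Q$ is a large fixed power of $p$. Their order is bounded independently of $f$. They can be singular on only $O(Q)$ discs, whereas every $G$-orbit meets $\gg Q^2$ discs. So any zero can be moved to an ordinary point of an equation, where its multiplicity is less than the order.

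Several ingredients come from earlier work. The passage from supersingular discs to quaternionic forms follows Howe~\cite{How}, and the study of Iwasawa modules through differential operators on flag varieties goes back to Ardakov and Wadsley~\cite{AW}. The bound $O(Q)$ is a version in families of the Gelfand--Kirillov bounds of Dospinescu, Pa\v sk\=unas and Schraen~\cite{DPS1,DPS2} and of Sorgdrager~\cite{Sor}, whose arguments we adapt.

When $D=1$ a neighbourhood of the ordinary locus remains. There we measure a form after dividing out powers of $E_{p-1}$, as in the factor filtration of Ahlgren, Raum and Richter~\cite{ARR}. In their language, Proposition~\ref{prop:depleted} says that a $p$-depleted newform has factor filtration $O(m)$ modulo $p^m$, uniformly in the weight. A weight bound for each fixed $m$ is due to Kiming, Rustom and Wiese~\cite{KRW}. To get linear growth we use, as Pan~\cite{Pan} does, a function that nearly commutes with the Hecke operators.

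Section~\ref{sec:prelim} collects the results we quote. Section~\ref{sec:unif} treats the uniformized locus, which settles the case $D>1$. Section~\ref{sec:ord} treats the rest of the modular curve and ends with the proofs of the statements above.

\section{Preliminaries}\label{sec:prelim}

An eigenform remains one if $N$ is replaced by a multiple prime to $D$. We therefore assume $N\ge5$, so that $\Gamma$ acts freely. Let $X$ be the connected curve $\Gamma\backslash\HH$, with its cusps if $D=1$. If $D>1$, let $p$ be an odd prime factor of $D$. If $D=1$, let $p\ge5$ be a prime not dividing $N$. We fix an isomorphism $\CC\cong\CC_p$ and normalize $|p|=1/p$. An eigenform $f$ of weight $k=2\kappa$ gives a $\kappa$-fold differential $f(\tau)\,d\tau^\kappa$ on $X_{\CC_p}$, with the same zeros away from the cusps. Discs of a given radius are closed.

\subsection{Uniformization}\label{ssec:unif}

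Let $B$ be the definite quaternion algebra obtained from that of discriminant $D$ by changing the invariants at $p$ and $\infty$. Let $K^p\subset B^\times(\mathbb A^{p,\infty})$ be the level subgroup corresponding to $\Gamma$. The algebra $B_p$ has a basis $1,e_1,e_2,e_3$ with
\[
  e_1^2=\varepsilon,\qquad e_2^2=\delta,\qquad e_3=e_1e_2=-e_2e_1 .
\]
Here $\varepsilon\in\ZZ_p^\times$ is a nonsquare, $\delta=1$ if $D>1$, and $\delta=p$ if $D=1$. We let $B_p^\times$ act on $\PP^1$, with coordinate $z$, through
$e_1\mapsto\sqrt\varepsilon\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$e_2\mapsto\sqrt\delta\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

There are a smooth rigid curve $\cM$ over $\CC_p$ with an action of $B_p^\times/\ZZ_p^\times$, an equivariant \'etale map $\pi:\cM\to\PP^1$, and an isomorphism
\begin{equation}\label{eq:unif}
  B^\times\backslash\bigl(\cM\times B^\times(\mathbb A^{p,\infty})/K^p\bigr)\cong X^\circ
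\end{equation}
onto an open part of $X$, compatible with the Hecke correspondences away from $DNp$.
\begin{itemize}
\item If $D>1$, then $X^\circ=X$ and $\cM=\Omega\times\ZZ$, with $\pi$ the projection (\v Cerednik--Drinfeld; see~\cite{BC,RZ}). Here $\Omega$ is the complement in $\PP^1$ of the compact set of points fixed by a nontrivial unipotent element of $B_p^\times$.
\item If $D=1$, then $X^\circ$ is the supersingular locus, $\cM$ is a disjoint union of open Lubin--Tate discs, and $\pi$ is the Gross--Hopkins period map~\cite{GH,RZ}. The units of the maximal order of $B_p$ act continuously on the Banach algebra of each closed concentric subdisc.
\end{itemize}

Put $Y=B^\times\backslash B^\times(\mathbb A^\infty)/\ZZ_p^\times K^p$. Let $\tilde f(g^p)$ be the pullback of $f\,d\tau^\kappa$ to $\cM\times\{g^p\}$. Then $F(g_p,g^p)=g_p^{-1}\cdot\tilde f(g^p)$ is a Hecke eigenfunction on $Y$ with values in the $\kappa$-fold differentials on $\cM$, and
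\begin{equation}\label{eq:equiv}
  F(yg^{-1})=g\cdot F(y),\qquad \ord_{gx}F(yg^{-1})=\ord_xF(y)\qquad(g\in B_p^\times).
\end{equation}
As $X$ is connected, no $F(y)$ vanishes identically on a disc.

Given a quasi-compact open set $\cU\subset\cM$, put
\[
  \fg=p^s(\ZZ_pe_1+\ZZ_pe_2+\ZZ_pe_3),\qquad G=\exp\fg .
\]
We choose $\rho_0\in p^{\ZZ}$ and $s\ge2$, with $p^{1-s}\le\rho_0<1$, so that the following holds. \emph{Every $x\in\cU$ with $|\pi(x)|\le1$ has a $G$-stable neighbourhood $\Delta$ that $\pi$ maps isomorphically onto the disc $|z-\pi(x)|\le\rho_0$.} The inverse function theorem gives a uniform $\rho_0$ because $\cU$ is quasi-compact, and for large $s$ the group $G$ moves the points of $\cU$ uniformly little. We identify $\Delta$ with its image. For $g\in G$, both $gz-z$ and $(gz)'-1$ have norm at most $p^{-s}$ on the unit disc. Hence, for every $\kappa$,
\begin{equation}\label{eq:small}
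  \|g-1\|\le1/p\quad\text{on }\mathcal O(\Delta)\,dz^\kappa .
\end{equation}

\subsection{The Hecke algebra}

The torsion-free group $G$ acts on $Y$ with finite, hence trivial, stabilizers and with finitely many orbits. So $M=\ZZ_p[[Y]]$, with $g[y]=[yg^{-1}]$, is free of some rank $h$ over $\Lambda=\ZZ_p[[G]]$. Let $\TT\subset\operatorname{End}_\Lambda(M)$ be the closed subalgebra generated by the Hecke operators away from $DNp$.

For even $n\ge0$ let $W_n=\operatorname{Sym}^n\otimes\det^{-n/2}$, over $\CC_p$. Then $\Hom_\Lambda(M,W_n)$ is a space of classical automorphic forms on $B^\times$. The action of $\TT$ on it is diagonalizable, and each eigensystem has a two-dimensional Galois representation whose Hodge--Tate weights differ by $n+1$. These representations glue in the usual way to a pseudocharacter with values in $\TT$. Consequently $\TT$ is a finite product of complete Noetherian local rings (see~\cite{Che}).

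Let $\fa$ be the ideal of those $t\in\TT$ that map $M$ into $\mathfrak m_\Lambda M$, where $\mathfrak m_\Lambda$ is the maximal ideal of $\Lambda$. It is an ideal of definition. Let $\TT_j$ be the $p$-adic completion of $\TT[\fa^j/p]\subset\TT[1/p]$. The affinoids $\operatorname{Sp}\TT_j[1/p]$ exhaust the generic fibre of $\operatorname{Spf}\TT$. The coefficients of the Sen polynomial are rigid analytic functions on this generic fibre. This is Sen's theorem~\cite{Sen} in its form for pseudocharacters; see~\cite{PQ} and~\cite[Definition~2.13]{JP}. Taking the discriminant gives the following.

\begin{proposition}[\cite{Sen,PQ,JP}]\label{prop:sen}
There is an element $\chi\in\varprojlim_j\TT_j[1/p]$ that takes the value $(n+1)^2$ at every eigensystem in $\Hom_\Lambda(M,W_n)$, for every even $n$.
\end{proposition}

\subsection{Distribution algebras}

The group $G$ is uniform, with generators $g_i=\exp(p^se_i)$. Put $b_i=g_i-1$ and $b^\alpha=b_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3}$. Let $A^\circ$ be a Noetherian, $p$-adically complete, $p$-torsion-free $\ZZ_p$-algebra. Put $\bar A=A^\circ/p$, and give $A=A^\circ[1/p]$ the $p$-adic norm with unit ball $A^\circ$. For $r\in p^{\QQ}$ with $1/p<r<1$, let $\cD_r(A)$ be the algebra of series $\sum a_\alpha b^\alpha$ with $a_\alpha\in A$ and $\|a_\alpha\|r^{|\alpha|}\to0$, normed by the maximum of these numbers. By Schneider and Teitelbaum~\cite[\S4]{ST} and extension of scalars, the norm is submultiplicative and the graded ring is commutative:
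\[
  \gr\cD_r(A)=\bar A[\varpi^{\pm1}][X_1,X_2,X_3].
\]
Here $\varpi$ and $X_i$ are the symbols of $p$ and $b_i$. The series with coefficients in $A^\circ$ form a Noetherian subring $\Lambda_A$. The ring $\Lambda_A/p$ is complete for the filtration by degree in $b$, with graded ring $\bar A[X_1,X_2,X_3]$.

The algebra $\cD=\varprojlim_r\cD_r(\QQ_p)$ is dual to the locally analytic functions on $G$. The matrix coefficients of the $W_n$ span the regular functions on $\operatorname{PGL}_2$, and these are dense by Amice's theorem (see~\cite[\S1]{DPS1}). Thus \emph{an element of $\cD$ that kills every $W_n$ is zero}. The Lie algebra embeds in $\cD$ by $p^se_i\mapsto\ell_i=\log g_i$. The Casimir element
\begin{equation}\label{eq:cas}
  \mathcal C=1+\frac{\delta\ell_1^2+\varepsilon\ell_2^2-\ell_3^2}{p^{2s}\varepsilon\delta}
\end{equation}
is central and acts on $W_n$ by $(n+1)^2$.

We write $A\langle T/R\rangle$ for the ring of series $\sum a_iT^i$ with $\|a_i\|R^i\to0$.

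\subsection{Overconvergent forms}\label{ssec:oc}

This subsection concerns $D=1$ and is used only in Section~\ref{sec:ord}. It applies to every level dividing $N$; for levels below $5$ one takes invariants on an auxiliary cover.

Put $E=E_{p-1}$ and $\eta(x)=v_p(E(x))$. For rational $0\le v<1$ let $X(v)=\{\eta\le v\}$. For $g\in\mathrm M_k(v)=H^0(X(v),\omega^k)$ define
\[
  \|g\|(x)=|g(x)|\,p^{k\eta(x)/(p-1)},\qquad |g|_v=\sup_{x\in X(v)}\|g\|(x).
\]
Multiplication by $E$ is an isometry for these norms. Write $x\sim x'$ if the underlying elliptic curves are linked by an isogeny of degree prime to $p$. We use the following facts from Katz~\cite{Kat}.
\begin{enumerate}
\item[(O1)] $|g|_0=\sup_n|a_n(g)|$.
\item[(O2)] If $x\in X(v)$ and $x'\sim x$, then $\eta(x')=\eta(x)$. For $p\nmid n$ we have $\|T_ng\|(x)\le\sup_{x'\sim x}\|g\|(x')$.
\item[(O3)] For $v<1/(p+1)$, division by the canonical subgroup is a finite flat map $\varphi:X(v)\to X(pv)$ of degree $p$, with $\eta(\varphi x)=p\eta(x)$. The dual isogeny multiplies differentials by an element of valuation $\eta(x)$.
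\end{enumerate}
Since $k+k/(p-1)=pk/(p-1)$, (O3) shows that the operator $V:q\mapsto q^p$ satisfies $\|Vg\|(x)=\|g\|(\varphi x)$. The operator $U$ is $p^{-1}$ times the trace along $\varphi$. The $p$-depletion $\Pi=1-VU$ deletes the $a_n$ with $p\mid n$ and commutes with $T_n$ for $p\nmid n$. For $v<1/(p+1)$ and $x\in X(v)$ we obtain
\begin{equation}\label{eq:VPi}
  |Vg|_v=|g|_{pv},\qquad \|\Pi g\|(x)\le p\max_{\varphi x'=\varphi x}\|g\|(x').
\end{equation}

The forms $E$ and $E_{p+1}$ have no common zero modulo $p$. So $u=E_{p+1}^{p-1}/E^{p+1}$ is a finite map $X\to\PP^1$ over $\ZZ_p$, and $X(v)=\{|u|\le p^{(p+1)v}\}$. For $g\in\mathrm M_k(v)$, the function $g^{p-1}/E^k$ has absolute value $\|g\|^{p-1}$. Let $T^a+c_1(u)T^{a-1}+\dots+c_a(u)$ be its characteristic polynomial over the $u$-line. Then $|g|_w^{p-1}$ is the maximum of the $|c_j|^{1/j}$ on $|u|\le p^{(p+1)w}$. Hence \emph{$\log|g|_w$ is convex and nondecreasing for $0\le w\le v$, and $|g|_w$ is attained at a point with $\eta=w$}.

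\begin{lemma}\label{lem:u}
If $0<\eta(x)=v\le\frac12$ and $x'\sim x$, then $|1-u(x')/u(x)|\le p^{-v}$.
\end{lemma}

\begin{proof}
Identify the differentials of the two curves by the isogeny. The Hasse invariant is compatible with \'etale isogenies, so $E(x')/E(x)\equiv1\pmod{p^{1-v}}$. Its zeros are simple, so modulo $p^v$ both curves are constant and supersingular. The isogeny is then constant too, having \'etale kernel. By Robert's theorem (\cite{Rob}; see~\cite[\S7]{Edi}), such an isogeny multiplies $E_{p+1}$ by its degree. It therefore preserves the unit $E_{p+1}^{p-1}$ modulo $p^v$.
\end{proof}

\section{Zeros in the uniformized locus}\label{sec:unif}

This section is devoted to the following bound.

\begin{theorem}\label{thm:unif}
Let $\cU\subset\cM$ be quasi-compact and open. Then $\ord_xF(y)$ is bounded as $f$ runs over all eigenforms, $x$ over $\cU$, and $y$ over $Y$.
\end{theorem}

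The element $e_2$ acts by $z\mapsto1/z$. By \eqref{eq:equiv}, after replacing $\cU$ by $\cU\cup e_2\cU$ we need only consider $|\pi(x)|\le1$. We fix $G$ and $\rho_0$ for this set, as in Section~\ref{ssec:unif}.

\subsection{A module common to all eigenforms}

Given $f$ and one of the discs $\Delta$, the rule $[y]\mapsto F(y)|_\Delta$ defines a nonzero continuous $\Lambda$-linear map $\iota:M\to\mathcal O(\Delta)\,dz^\kappa$. It satisfies $\iota\circ t=\lambda(t)\iota$ for a homomorphism $\lambda:\TT\to\mathcal O_{\CC_p}$. By \eqref{eq:small} we have $|\lambda(t)|\le1/p$ for $t\in\fa$. Put
\[
  A^\circ=\ZZ_p[\sqrt\varepsilon,\sqrt\delta]\otimes_{\ZZ_p}\TT_1\langle\bk\rangle,
\]
where $\bk$ is a variable. A \emph{specialization} is a $\ZZ_p[\sqrt\varepsilon,\sqrt\delta]$-algebra map $A\to\CC_p$ that sends $A^\circ$ into $\mathcal O_{\CC_p}$. Thus $\lambda$ extends to a specialization with $\lambda(\bk)=\kappa$.

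Let $\cN\subset\Lambda_A\otimes_\Lambda M=\Lambda_A^h$ be the $p$-saturation of the submodule generated by the elements $1\otimes tm-t\otimes m$, for $t\in\TT$ and $m\in M$. Write $\cD_r=\cD_r(A)$ and $\bar\cN=\cN/p\cN\subset(\Lambda_A/p)^h$, and define
\[
  M_r=\cD_r^h/\cD_r\cN,\qquad M_{\gr}=\bar A[X_1,X_2,X_3]^h/\gr\bar\cN .
\]
These modules do not depend on $f$. By \eqref{eq:small}, each $\iota$ extends to a $\cD_r$-linear map on $M_r$, with $A$ acting on the target through $\lambda$. The next lemma corresponds to the comparison of graded modules in~\cite{Sor}.

\begin{lemma}\label{lem:graded}
For $r$ close to $1$, the submodule $\cD_r\cN$ is closed and $\gr M_r=M_{\gr}[\varpi^{\pm1}]$.
\end{lemma}

\begin{proof}
Choose finitely many $n_i\in\cN$ whose reductions have initial forms $\sigma_i$, of degrees $d_i$, that generate $\gr\bar\cN$. By completeness the $n_i$ generate $\bar\cN$, and hence $\cN$. Choose finitely many homogeneous generators of the syzygies among the $\sigma_i$.

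Let $\sum\gamma_i\sigma_i=0$ be one of them, of degree $e$, and lift each $\gamma_i$ to $\Lambda_A/p$. The resulting combination of the $\bar n_i$ has degree greater than $e$. It is therefore a combination of the $\bar n_i$ with coefficients of degree greater than $e-d_i$. Subtracting gives an exact relation modulo $p$. Lift this to $\Lambda_A$. The error lies in $\cN\cap p\Lambda_A^h=p\cN$, so it can be removed by changing the coefficients by multiples of $p$. We obtain $\sum c_in_i=0$, where $c_i\equiv\gamma_i$ modulo $p$ and terms of higher degree.

Take $r$ so close to $1$ that $r^{d_i}>1/p$ and $r^e>1/p$ for all these $d_i$ and $e$. Multiples of $p$ are then negligible. Thus $n_i$ has symbol $\sigma_i$, and $c_i$ has norm at most $r^{e-d_i}$, with class $\gamma_i$ in that degree. Our syzygies still generate after adjoining $\varpi^{\pm1}$. So every homogeneous syzygy of the $\sigma_i$ over $\gr\cD_r$ lifts to a relation among the $n_i$.

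Let $n=\sum a_in_i\ne0$ with $a_i\in\cD_r$. If $\max\|a_i\|r^{d_i}>\|n\|$, the leading terms form a syzygy, and subtracting its lift lowers the maximum. The norms lie in a discrete subgroup of $\mathbb R_{>0}$, so after finitely many steps $\max\|a_i\|r^{d_i}=\|n\|$. Hence $\cD_r\cN$ is complete, and its graded module is generated by the $\sigma_i$.
\end{proof}

We now apply the density argument of~\cite{DPS1}.

\begin{lemma}\label{lem:casimir}
For $r$ close to $1$, the element $\mathcal C$ acts on $M_r$ as the image of $\chi$ in $A$.
\end{lemma}

\begin{proof}
On $\cD_r(\QQ_p)\otimes_\Lambda M$ the algebra $\TT$ acts with norm at most $1$, and $\fa$ with norm at most $r$. The action therefore extends to $\TT_j$ once $r^j\le1/p$. These extensions are compatible, so $\chi$ is a $\cD$-linear endomorphism of $\cD\otimes_\Lambda M=\cD^h$. So is $\mathcal C$. By Proposition~\ref{prop:sen} and diagonalizability, both act on $\Hom_\cD(\cD^h,W_n)$ by $(n+1)^2$. The matrix entries of $\mathcal C-\chi$ thus kill every $W_n$, and so they vanish.

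Choose $t_i\in\TT[1/p]$ tending to $\chi$ in $\TT_j[1/p]$, and hence in $A$. For $m\in M$, the elements $1\otimes t_im-t_i\otimes m$ lie in the closed submodule $\cD_r\cN$. So does their limit $(\mathcal C-\chi)\otimes m$. As $\mathcal C-\chi$ is central in $\cD_r$, it kills $M_r$.
\end{proof}

Let $L$ and $\Xi$ be the elements of $\fg\otimes\QQ_p(\sqrt\varepsilon,\sqrt\delta)$ that act on differentials as the Lie derivatives along $z\,d/dz$ and $z^2d/dz$. Then $L=\pm\ell_1/(2\sqrt\varepsilon p^s)$. Put $\Theta=L-\bk\in\cD_r$. We have $\Theta\Xi=\Xi(\Theta+1)$, and on the coefficient $\phi$ of $\phi\,dz^\kappa$,
\begin{equation}\label{eq:action}
  \Theta\phi=z\phi',\qquad \Xi\phi=z(\Theta+2\kappa)\phi .
\end{equation}
For a power $Q=p^\nu$ set
\[
  r=p^{-p/((p-1)Q)},\qquad R=p^{\,s-p/(p-1)}Q>Q .
\]

\begin{proposition}\label{prop:rank}
There is an integer $d$ such that, for all large $Q$, the module $M_r$ is generated by $dQ$ elements over $A\langle\Theta/R\rangle$.
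\end{proposition}

\begin{proof}
At this radius the largest terms of $\ell_i=\sum(-1)^{j-1}b_i^j/j$ are those with $j=Q/p$ and $j=Q$. Both have norm $p^{-s}R$. With $Z_i=X_i^{Q/p}$, the symbol of $\ell_i$ is
\begin{equation}\label{eq:symbol}
  \varpi^{1-\nu}\bigl(Z_i+\varpi^{-1}Z_i^p\bigr).
\end{equation}
By \eqref{eq:cas} and Lemma~\ref{lem:casimir}, $\delta\ell_1^2+\varepsilon\ell_2^2-\ell_3^2$ acts on $M_r$ as an element of $A$ that does not depend on $Q$. For large $Q$ its symbol therefore kills $\gr M_r=M_{\gr}[\varpi^{\pm1}]$. So the coefficient of each power of $\varpi$ in this symbol kills $M_{\gr}$. In particular $M_{\gr}/X_1M_{\gr}$ is killed by
\[
  \varepsilon Z_2^2-Z_3^2\qquad\text{and}\qquad\varepsilon Z_2^{p+1}-Z_3^{p+1}.
\]
Since $\varepsilon^{(p+1)/2}\equiv-\varepsilon\pmod p$, it is killed by $Z_2^{p+1}$ and $Z_3^{p+1}$. It is therefore finite over $\bar A$. By the graded Nakayama lemma, $M_{\gr}$ is generated over $\bar A[X_1]$ by finitely many homogeneous elements. Their number $d$ does not depend on $Q$.

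The symbol \eqref{eq:symbol} of $\ell_1$ is a unit times a monic polynomial of degree $Q$ in $X_1$. So $\gr M_r$ is generated by $dQ$ homogeneous elements over $\gr A\langle L/R\rangle$. By completeness their lifts generate $M_r$ over $A\langle L/R\rangle=A\langle\Theta/R\rangle$.
\end{proof}

\subsection{Differential equations on small discs}

Fix a large $Q$ with $\rho=1/Q\le\rho_0$. Let $H$ be the fraction field of $\CC_p\langle\Theta/R\rangle$, with its Gauss absolute value. Let $H[z]$ be the skew polynomial ring with $a(\Theta)z=z\,a(\Theta+1)$. Its left ideals are principal. For a specialization $\lambda$, the space
\[
  \cV_\lambda=H\otimes_{A\langle\Theta/R\rangle,\lambda}M_r
\]
has dimension at most $dQ$ over $H$. The operator $\Xi$ acts on it by $\Xi(a(\Theta)\otimes m)=a(\Theta-1)\otimes\Xi m$. In accordance with \eqref{eq:action}, we make $\cV_\lambda$ an $H[z]$-module by letting $z$ act as $\Xi\,(\Theta+2\lambda(\bk))^{-1}$.

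Let $x\in\CC_p$ with $|x|\le1$. We call $P=\sum_j(z-x)^ja_j\in H[z]$ \emph{regular at $x$} if
\[
  |a_0|>\rho^j|a_j|\qquad\text{for all }j\ge1 .
\]

\begin{lemma}\label{lem:bad}
For every $\lambda$ there is a union $S_\lambda$ of at most $dQ$ discs of radius $\rho$ with the following property. If $|x|\le1$ and $x\notin S_\lambda$, then for every $m\in\cV_\lambda$ any generator of the annihilator of $m$ in $H[z]$ is regular at $x$.
\end{lemma}

\begin{proof}
Give $H[z]$ the norm $\|\sum(z-x)^ja_j\|=\max\rho^j|a_j|$. For $a\in H^\times$, the commutator of $a$ and $z-x$ is $z\,(a(\Theta+1)-a(\Theta))$, which has norm at most $|a|/R<\rho|a|$. So the norm is multiplicative, and the graded ring is a commutative polynomial ring in one variable over $\gr H$. The completion $\cE_x$ is therefore a domain, and $\cE_xP=\cE_x$ if and only if $P$ is regular at $x$.

Write a nonzero $P$ as $\sum z^jc_j$. Since $x$ is central, the $a_j$ are the Taylor coefficients at $x$ of the commutative polynomial $\sum c_jT^j\in H[T]$. Regularity at $x$ means that this polynomial has no root within distance $\rho$ of $x$ in a valued algebraic closure of $H$. It thus fails on at most $\deg P$ discs of radius $\rho$.

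Filter $\cV_\lambda$ with cyclic quotients $H[z]/H[z]P_i$. Then $\sum\deg P_i=\dim\cV_\lambda\le dQ$. Let $S_\lambda$ be the set where some $P_i$ is not regular. For $x\notin S_\lambda$ we get $\cE_x\otimes_{H[z]}\cV_\lambda=0$. The right $H[z]$-module $\cE_x$ is torsion-free, hence flat. So $\cE_x\otimes_{H[z]}H[z]m=0$ for every $m$, which is the assertion.
\end{proof}

The next two statements provide uniformity in $\lambda$. An \emph{operator over $A$} is a finite sum $P=\sum z^jc_j(\Theta)$ with $c_j\in A\langle\Theta/R\rangle$.

\begin{lemma}\label{lem:list}
For each $m\in M_r$ there is a finite set of operators over $A$ with the following property. For every $\lambda$ the set contains a $P$ such that $\lambda(P)$ generates the annihilator of $m$ in $\cV_\lambda$, and $\lambda(P)\iota(m)=0$ for every $\iota$ belonging to $\lambda$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a prime ideal of $A$. By Noetherian induction it suffices to find $a\in A\setminus\mathfrak p$ and one operator that serves for all $\lambda$ with $\lambda(\mathfrak p)=0$ and $\lambda(a)\ne0$.

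The module $M_r/\mathfrak pM_r$ is finite over the domain $A'=(A/\mathfrak p)\langle\Theta/R\rangle$. Let $n\ge0$ be least such that $m,\Xi m,\dots,\Xi^nm$ are linearly dependent in it. Moving coefficients to the right gives
\[
  \sum_{j\le n}\Xi^j\gamma_j(\Theta)\,m\in\mathfrak pM_r,
\]
with $\gamma_n$ nonzero in $A'$. There is also an $A'$-linear map $M_r/\mathfrak pM_r\to A'^n$ under which $m,\dots,\Xi^{n-1}m$ have nonzero determinant $\gamma$. Let $a$ lift the product of a nonzero coefficient of $\gamma$ and a nonzero coefficient of $\gamma_n\bmod\mathfrak p$.

If $\lambda(\mathfrak p)=0$ and $\lambda(a)\ne0$, then $m,\dots,\Xi^{n-1}m$ stay independent in $\cV_\lambda$. So the relation specializes to a nonzero one of least order. Moreover $\iota$ kills $\mathfrak pM_r$. By \eqref{eq:action} we may take
\[
  P=\sum_{j\le n}z^j(\Theta+2\bk)(\Theta+2\bk+1)\cdots(\Theta+2\bk+j-1)\,\gamma_j(\Theta).\qedhere
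\]
\end{proof}

The first step of the next proof is the classical argument of Bautin (see~\cite{FY}).

\begin{proposition}\label{prop:ode}
For each operator $P$ over $A$ there is an integer $\mu_0$ with the following property. Suppose that $0<|x|\le1$ and that $\lambda(P)$ is regular at $x$. If $\phi\ne0$ is analytic on $|z-x|\le\rho$ and $\lambda(P)\phi=0$, then $\ord_x\phi<\mu_0$.
\end{proposition}

\begin{proof}
Write $P=\sum_{j\le n}z^jc_j$ with $c_j=\sum_ic_{ji}\Theta^i$, and put $\beta=\max_j|\lambda(c_j)|$. The ideal of $A$ generated by all the $c_{ji}$ is closed and is generated by finitely many of them. By the open mapping theorem, every $c_{ji}$ is a combination of these with coefficients of norm $O(\|c_{ji}\|)$. Hence $|\lambda(c_{ji})|\ll\|c_{ji}\|\beta$, uniformly in $\lambda$. Since $\|c_{ji}\|R^i\to0$, there is a $\mu_0$, independent of $\lambda$, such that
\[
  |\lambda(c_{ji})|R^i<\rho^n\beta\qquad\text{for }i\ge\mu_0 .
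\]

Write $\lambda(P)=\sum(z-x)^ja_j$. As $|x|\le1$ we have $\max|a_j|=\beta$, so regularity gives $|a_0|\ge\rho^n\beta$. Since $a_0=\sum x^j\lambda(c_j)$, its Weierstrass degree $\mu$ is less than $\mu_0$.

Let $\cE_x^+\subset\cE_x$ be the closed subring of series with coefficients in $\CC_p\langle\Theta/R\rangle$. It acts on the analytic functions on $|z-x|\le\rho$, because $z\,d/dz$ has norm at most $1/\rho<R$ there. Let $J\in\cE_x^+$. Weierstrass division of its coefficients gives $J=J_1a_0+J_2$, where $\|J_1\|\,|a_0|\le\|J\|$, $\|J_2\|\le\|J\|$, and $J_2$ has degree less than $\mu$ in $\Theta$. Then
\[
  J=J_1\lambda(P)+J_2-J_1\bigl(\lambda(P)-a_0\bigr).
\]
By regularity the last term is smaller than $J$ by a fixed factor. Starting from $J=\Theta^\mu$ and iterating, we obtain
\[
  \Theta^\mu=J'\lambda(P)+\sum_{i<\mu}\psi_i(z)\Theta^i
\]
with $J'\in\cE_x^+$ and $\psi_i$ analytic on the disc. Thus $\phi$ satisfies a linear differential equation of order $\mu$ with analytic coefficients and leading coefficient $z^\mu$. As $x\ne0$, a nonzero solution vanishes at $x$ to order less than $\mu$.
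\end{proof}

\subsection{Moving a zero to a regular point}

\begin{lemma}\label{lem:orbit}
There is a constant $c_0$ such that, for every $x\in\pi(\cU)$ with $|x|\le1$ and every disc $S$ of any radius $\rho$, the set $\{g\in G:gx\in S\}$ has normalized Haar measure at most $c_0\rho^2$.
\end{lemma}

\begin{proof}
The group $G$ acts isometrically on the unit disc. So the set is empty or a coset of the subgroup $\{g:|gx-x|\le\rho\}$. For $\xi=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)\in\fg$ put $\xi(x)=\beta+2\alpha x-\gamma x^2$. We have $\exp\xi=t_0+t_1\xi$ with $t_0,t_1\in1+p\ZZ_p$, whence $|(\exp\xi)x-x|=|\xi(x)|$. The map $\exp$ preserves Haar measure, so we must bound the measure of $\{\xi\in\fg:|\xi(x)|\le\rho\}$.

The seminorm $\xi\mapsto|\xi(x)|$ is diagonal in some $\ZZ_p$-basis $\xi_1,\xi_2,\xi_3$ of $\fg$. Order the basis so that $|\xi_1(x)|\ge|\xi_2(x)|\ge|\xi_3(x)|$. The measure is then at most $\rho^2/|\xi_2(x)|^2$, and it remains to bound $|\xi_2(x)|$ from below.

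Suppose there is no such bound. By compactness of the set of bases, there are independent $\xi,\xi'\in\fg$ and points $x_i\in\pi(\cU)$ with $|x_i|\le1$ such that $\xi(x_i)\to0$ and $\xi'(x_i)\to0$. A subsequence of the $x_i$ converges to a common root $x_\infty$ of these two nonzero polynomials. Then $\xi$ and $\xi'$ span the Borel subalgebra fixing $x_\infty$. So $1+[\xi,\xi']$ is a nontrivial unipotent element of $B_p^\times$ that fixes $x_\infty$. If $D=1$ this is impossible, as $B_p$ is a division algebra. If $D>1$ it gives $x_\infty\notin\Omega$, although the quasi-compact set $\pi(\cU)$ has positive distance from the complement of $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Fix $Q$ large enough for the preceding results and such that
\[
  c_0(dQ+1)<Q^2 .
\]
The open subgroup $G'=\exp(Q\fg)$ moves points of the unit disc by at most $\rho=1/Q$. Let $Y_0$ be a set of representatives for the finite set $Y/G'$. Lemma~\ref{lem:list}, applied to $[y_0]$ for each $y_0\in Y_0$, gives finitely many operators. Let $\mu_0$ be the largest of the integers that Proposition~\ref{prop:ode} attaches to them. None of these choices involves an eigenform.

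Now take $f$, $y$, and $x\in\cU$ with $|\pi(x)|\le1$. Let $\Delta\ni x$, $\iota$ and $\lambda$ be as above. The set $S=S_\lambda\cup\{|z|\le\rho\}$ is a union of at most $dQ+1$ discs of radius $\rho$. By Lemma~\ref{lem:orbit} there is $g\in G$ with $gx\notin S$. This persists if we multiply $g$ on the left by an element of $G'$, so we may assume that $y_0=yg^{-1}$ lies in $Y_0$.

By Lemmas~\ref{lem:bad} and~\ref{lem:list}, one of our operators has a specialization that kills $\iota([y_0])=F(y_0)|_\Delta$ and is regular at $gx\ne0$. Proposition~\ref{prop:ode} and \eqref{eq:equiv} give
\[
  \ord_xF(y)=\ord_{gx}F(y_0)<\mu_0 .\qedhere
\]
\end{proof}

\section{Zeros near the ordinary locus}\label{sec:ord}

Until the final proofs we assume $D=1$. Implied constants depend only on $N$ and $p$.

\begin{theorem}\label{thm:ord}
There is $v_0>0$ such that every eigenform has $O(1)$ zeros in $X(v_0)$, counted with multiplicity and including those at the cusps.
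\end{theorem}

\subsection{Bounds for newforms}

Put
\[
  v=\frac1{2p^2},\qquad v_1=\frac{v}{2p(p+1)},\qquad \varrho=p^{(p+1)v}.
\]
Let $f$ be a normalized newform of weight $k$ and level dividing $N$. In this subsection we work at the level of $f$.

Write $k=k_0+(p-1)k_1$ with $0\le k_0<p-1$. The algebraic sections of $\omega^{k_0}$ on $\{E\ne0\}$ form a finite free $\QQ_p[u]$-module. Fix a basis $(m_j)$ for each $k_0$. Every $g\in\mathrm M_k(w)$ is uniquely of the form
\[
  g=E^{k_1}\sum_jg_j(u)\,m_j,
\]
with $g_j$ analytic on $|u|\le p^{(p+1)w}$. For each $w\in\{0,v_1,v,2v\}$, the norm $|g|_w$ is equivalent to the largest Gauss norm of the $g_j$ on that disc. The constants do not depend on $k$, since multiplication by $E$ is an isometry. Let $\cP_i$ be the space of those $g$ for which every $g_j$ is a polynomial of degree less than $i$.

\begin{proposition}\label{prop:depleted}
The distance from $f^*=\Pi f$ to $\cP_i$ in the norm $|\cdot|_0$ is $O(p^{-vi/(2p)})$. Consequently $|f^*|_{v_1}\ll1$.
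\end{proposition}

\begin{proof}
Let $\beta=\sum c_na_n$ be a finite $\ZZ_p$-linear combination of Fourier coefficients that vanishes on $\cP_i$. We first show that
\begin{equation}\label{eq:beta}
  |\beta(f^*)|\ll p^{-vi/(2p)} .
\end{equation}
The operator $t=\Pi\sum_{p\nmid n}c_nT_n$ satisfies $tf^*=\beta(f^*)f^*$.

Let $g\in\mathrm M_k(2v)$. Truncating the $g_j$ and using (O1) gives $|\beta(g)|\ll\varrho^{-2i}|g|_{2v}$. We have $a_m(tg)=\beta(\Pi T_mg)$ if $p\nmid m$, and $a_m(tg)=0$ otherwise. So (O1), (O2) and \eqref{eq:VPi} give $|tg|_0\ll\varrho^{-2i}|g|_{2v}$. They also give $|tg|_{2v}\le p|g|_{2v}$. By convexity,
\begin{equation}\label{eq:loss}
  |tg|_v\ll\varrho^{-i}|g|_{2v}.
\end{equation}

To bound an eigenvalue we must recover the loss of radius in \eqref{eq:loss}. Choose $x$ with $\eta(x)=v$ and $\|f^*\|(x)=|f^*|_v$. Let $x_1,\dots,x_p$ be the fibre of $\varphi$ through $x$, and put
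\[
  \psi(u)=\prod_{l=1}^p\bigl(1-u/u(x_l)\bigr).
\]
On $|u|\le\varrho$ this polynomial has norm $1$ and Weierstrass degree $p$. Let $J=\lfloor i/(2p)\rfloor$. Division by $\psi^J$ gives
\[
  f^*=g+\psi^Jg',\qquad g\in\cP_{pJ},\qquad |g|_v,\ |g'|_v\ll|f^*|_v .
\]
We have $|g|_{2v}\ll\varrho^{pJ}|f^*|_v$, so \eqref{eq:loss} gives $|tg|_v\ll\varrho^{-i/2}|f^*|_v$. By (O2) and \eqref{eq:VPi}, the value of $t(\psi^Jg')$ at $x$ is controlled by the points $x'\sim x_l$. At these points $|\psi|\le p^{-v}$, by Lemma~\ref{lem:u}. Therefore
\[
  |\beta(f^*)|\,|f^*|_v=\|tf^*\|(x)\ll\bigl(\varrho^{-i/2}+p^{-vJ}\bigr)|f^*|_v ,
\]
which proves \eqref{eq:beta}.

The space $\cP_i$ is spanned by $q$-expansions with bounded coefficients in $\QQ_p$. So it has a basis $h_l\in\ZZ_p[[q]]$ with $a_{n_{l'}}(h_l)=\delta_{ll'}$ for suitable indices $n_{l'}$. For each $n$, the functional $a_n-\sum_la_n(h_l)a_{n_l}$ vanishes on $\cP_i$. Its value at $f^*$ is the $n$th coefficient of $f^*-\sum_la_{n_l}(f^*)h_l$. The first assertion now follows from \eqref{eq:beta} and (O1).

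It shows that the coefficient of $u^i$ in each $f^*_j$ is $O(p^{-vi/(2p)})=O(p^{-(p+1)v_1i})$. This gives the second assertion.
\end{proof}

\begin{proposition}\label{prop:newform}
We have $|f|_{v_1/2}\ll1$.
\end{proposition}

\begin{proof}
We show that $|f|_{v_1/2}\le|f^*|_{v_1}$. Suppose not, and put $\Phi(w)=\log_p|f|_w$ for $0\le w<1$. This function is convex, with $\Phi(0)=0$. Also $\Phi(v_1/2)>0$, since $|f^*|_{v_1}\ge1$. So its slopes on $[v_1/2,1)$ are positive and nondecreasing. It follows that $\Phi(pw)-\Phi(w)$ and $\Phi(p^2w)-\Phi(pw)$ are strictly increasing for $v_1/2\le w\le v_1$.

If $\epsilon$ is the character of $f$, then
\[
  f^*=f-a_p(f)\,Vf+\epsilon(p)p^{k-1}V^2f .
\]
By \eqref{eq:VPi}, the logarithmic norms of the three terms on $X(w)$ are
\[
  \Phi(w),\qquad\Phi(pw)-v_p(a_p(f)),\qquad\Phi(p^2w)-(k-1).
\]
These are pairwise distinct for all but at most three $w\in[v_1/2,v_1]$. For any other rational $w$ in this interval a single term dominates. Then $|f^*|_{v_1}\ge|f^*|_w\ge|f|_w\ge|f|_{v_1/2}$, a contradiction.
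\end{proof}

\subsection{Counting zeros}

\begin{proof}[Proof of Theorem~\ref{thm:ord}]
An eigenform can be written as $f(\tau)=\sum_{n\mid N/N'}c_ng(n\tau)$, with $g$ a normalized newform of some level $N'\mid N$. Scale $f$ so that $\max|c_n|=1$. If $n$ is least with $|c_n|=1$, then $|a_n(f)|=1$. Hence $|f|_0=1$. Up to a unit, $g(n\tau)$ is the pullback of $g$ along an isogeny of degree prime to $p$. So (O2) and Proposition~\ref{prop:newform} give $|f|_{v_1/2}\ll1$.

The norm of $f^{p-1}/E^k$ along $u$ is a polynomial in $u$. Its Gauss norm on $|u|\le1$ equals $1$, because $f$ has nonzero reduction and $X$ is irreducible modulo $p$. Its Gauss norm on $|u|\le p^{(p+1)v_1/2}$ is $O(1)$. By the Newton polygon it has $O(1)$ zeros in $|u|\le p^{(p+1)v_1/4}$. We may therefore take $v_0=v_1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X'=X$ if $D>1$, and let $X'=\{\eta\ge v_0\}$ if $D=1$. In both cases $X'$ is a quasi-compact part of $X^\circ$. So it lies in the image under \eqref{eq:unif} of $\cU\times B^\times(\mathbb A^{p,\infty})$, for some quasi-compact open $\cU\subset\cM$. Theorem~\ref{thm:unif} bounds the order of $f$ at the points of $X'$. If $D=1$, Theorem~\ref{thm:ord} bounds it at all other points.
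\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distinct}]
Enlarging $N$ changes the number of distinct zeros by a bounded factor. On $X$ the form $f$ has $k\operatorname{vol}(\Gamma\backslash\HH)/(4\pi)$ zeros with multiplicity. The cusps contribute $O(1)$ by Theorem~\ref{thm:ord}, and every other point contributes at most $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:L}]
Let $f'$ be the Jacquet--Langlands transfer of $f$ to an Eichler order of level $N$ in the quaternion algebra of discriminant $D$. It is an eigenform on $\Gamma_1^D(N)$. By the hypothesis on $K$, the ring $\mathcal O_K$ embeds in this order. Let $\tau\in\HH$ be its fixed point, and put $n=\ord_\tau f'\le C(D,N)$.

The lower derivatives of $f'$ vanish at $\tau$. So the $n$th Maass--Shimura derivative of $f'$ at $\tau$ is a nonzero multiple of $f'^{(n)}(\tau)\ne0$. Its adelic lift therefore gives a nonzero function on the compact group $K^\times\mathbb A^\times\backslash\mathbb A_K^\times/\widehat{\mathcal O}_K^\times$, which transforms under $\CC^\times$ by $(z/\bar z)^{\pm(k/2+n)}$. The period of this function against some character $\xi$ of the group is nonzero. By Waldspurger's theorem~\cite{Wal}, a nonzero toric period forces $L(\frac12,f\times\xi)\ne0$. Replacing $\xi$ by its Galois conjugate if necessary fixes the sign of the infinity type and leaves the $L$-function unchanged.
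\end{proof}

\end{document}
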